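# Spreading wave packets and the failure of soliton resolution for the mass-critical gKdV equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that soliton resolution, as a statement about all global solutions, is false for the focusing $L^2$-critical equation $\partial_tu+\partial_x(\partial_x^2u+u^5)=0$. Let $Q$ be the ground state. At every mass $M\ge\sqrt{6/5}\,\|Q\|_{L^2}^2$ we construct a solution with Schwartz initial datum which is global forward in time, bounded in every $H^k$, and tends to zero in $L^\infty$, but does not scatter. It is asymptotic to the sum of a free wave and a left-moving wave packet of width $t^{1/3}$ and mass $\sqrt{6/5}\,\|Q\|_{L^2}^2$. There is no sequence of times along which it resolves into a free wave and finitely many rescaled profiles.

**Keywords.** Generalized Korteweg–de Vries equation, critical mass, soliton resolution, wave packet

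## 1 Introduction

This paper concerns real solutions of the focusing $L^2$-critical generalized Korteweg–de Vries equation
$$\partial_tu+\partial_x(\partial_x^2u+u^5)=0,\qquad x\in\mathbb R.\tag{1.1}$$
We write $\|\cdot\|$ for the $L^2$ norm and $(f,g)=\operatorname{Re}\int f\bar g$. The mass $\|u\|^2$ is conserved, and it is invariant under the scaling $u\mapsto\lambda^{-1/2}u(\lambda^{-3}t,\lambda^{-1}x)$. Up to symmetries, the solitons are $Q(x-t)$, where
$$Q(y)=\frac{3^{1/4}}{\sqrt{\cosh 2y}},\qquad Q''+Q^5=Q .$$
We set
$$m=\|Q\|^2,\qquad \kappa=(3/10)^{1/4},\qquad M_*=2\kappa^2m=\sqrt{6/5}\;m .$$

The soliton resolution conjecture predicts that a global solution splits, for large times, into solitons and free radiation (see Tao [18] for a survey). We use a very weak formulation, which allows arbitrary profiles, arbitrary scales and a choice of times.

**Definition 1.1.** A solution $u\in C([0,\infty);L^2)$ *resolves* if there are $J\ge0$, functions $f,W_1,\dots,W_J\in L^2$, times $t_n\to+\infty$ and parameters $\lambda_{j,n}>0$, $x_{j,n}\in\mathbb R$ such that
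$$\Big\|u(t_n)-e^{-t_n\partial_x^3}f-\sum_{j=1}^J\lambda_{j,n}^{-1/2}W_j\Big(\frac{\cdot-x_{j,n}}{\lambda_{j,n}}\Big)\Big\|\tag{1.2}$$
tends to $0$.

Two lines of work lead to the question whether every global solution resolves.

The first concerns masses below or near $m$. Small solutions scatter (Kenig–Ponce–Vega [5]). Scattering for all masses below $m$ was recently proved by Zhang–Liu–Li [21] and in the preprint [22]. The latter also proves that, for some $\delta_0>0$, every solution of mass at most $m+\delta_0$ either scatters or resolves into one soliton and free radiation. The exotic regimes of Martel–Merle–Raphaël [9] and the flattening solitary waves of Martel–Pilod [10] show that the scale can behave in many ways, but these solutions are still built on the profile $Q$.

The second concerns oscillatory solutions. Following Christ–Colliander–Tao [2], Tao [17] and Killip–Kwon–Shao–Visan [6] showed that the envelope of a wave packet is governed by the quintic Schrödinger equation. The Schrödinger ground state, which is the scattering threshold for that equation by Dodson [3], corresponds to a packet of mass $M_*$. This approximation does not determine the fate of such a packet. The corrections to the envelope equation accumulate over long times, and the higher harmonics can radiate.

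Our main result shows that such a packet can persist forever while it spreads.

**Theorem 1.2.** *For every $M\ge M_*$ there are a solution $u\in C([0,\infty);\mathcal S(\mathbb R))$ of (1.1) with $\|u\|^2=M$ and a function $u_+\in\bigcap_kH^k$ with $\|u_+\|^2=M-M_*$ such that, for every $k$,*
$$\|u(t)-e^{-t\partial_x^3}u_+-B(t)\|_{H^k}=O(t^{-1/3})\qquad\text{as }t\to+\infty .$$
*Here*
$$B(t,x)=2\kappa\,\varepsilon(t)^{1/2}\,Q\big(\varepsilon(t)(x-X(t))\big)\cos(x+\gamma(t)),$$
$$\varepsilon(t)\sim\Big(\frac{5\pi}{3\sqrt{17}\,t}\Big)^{1/3},\qquad X(t)=-3t+O(t^{1/3}),\qquad\gamma(t)=t+O(t^{1/3}).$$

In particular $u$ is bounded in every $H^k$, and $\|u(t)\|_{L^\infty}$ is of order $t^{-1/6}$. For $M=M_*$ there is no radiation.

**Corollary 1.3.** *The solutions of Theorem 1.2 do not resolve. For every choice of functions, times and parameters, the lower limit of (1.2) is at least $\sqrt{M_*}$.*

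To our knowledge these are the first solutions of (1.1) with this property. They show that the constant $\delta_0$ of [22] is smaller than $(\sqrt{6/5}-1)m<0.096\,m$. We expect them to be unstable, and we make no claim about versions of the conjecture restricted to generic data.

The mechanism is a balance of mass. A formal breather of width $1/\varepsilon$, in the sense of the expansions studied by Segur–Kruskal [14], has mass $M_*-c\,\varepsilon^2+\cdots$. An explicit computation gives $c>0$. The deficit can be made up by a quadratic phase, which makes the packet spread according to $\varepsilon'\approx-\frac{\sqrt{17}}{5\pi}\varepsilon^4$. Similar balances drive the minimal mass blow-up solutions of Raphaël–Szeftel [13] and Le Coz–Martel–Raphaël [7].

We construct the packet to all orders and then solve backward from infinity. This scheme goes back to Merle [11], Bourgain–Wang [1] and Martel [8]. The main analytic step is a polynomial bound for the flow linearized around the oscillating packet. It combines normal forms, in the spirit of Shatah [15], with Weinstein's coercivity theorem [19].

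Section 2 constructs the approximate solution and Section 3 treats the linearized flow. Theorem 1.2 and Corollary 1.3 are proved in Section 4. The two appendices contain the computation of the decisive constant and some energy estimates.

## 2 Approximate solution

Let $\Lambda=\frac12+y\partial_y$, $L_+=-\partial_y^2+1-5Q^4$ and $L_-=-\partial_y^2+1-Q^4$. Define the real-linear operator
$$L\zeta=L_+\operatorname{Re}\zeta+iL_-\operatorname{Im}\zeta=-\zeta''+\zeta-3Q^4\zeta-2Q^4\bar\zeta .$$
Direct computation gives
$$L_+\Lambda Q=-2Q,\quad L_-(yQ)=-2Q',\quad L_-(y^2Q)=-4\Lambda Q,\quad L_-Q'=4Q^4Q'.\tag{2.1}$$

We use the following classical facts (Weinstein [19]). The kernel of $L$ is spanned by $iQ$ and $Q'$, and $L$ is a bijection on the Schwartz functions orthogonal to this kernel. Let $\rho$ be the even Schwartz solution of $L_+\rho=y^2Q$, and let
$$\mathcal K=\{Q,\ yQ,\ y^2Q,\ iQ',\ i\Lambda Q,\ i\rho\}.$$
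Then $(L\zeta,\zeta)\gtrsim\|\zeta\|_{H^1}^2$ when $\zeta\perp\mathcal K$. Hence, for a large constant $C$,
$$\widetilde L=L+C\sum_{f\in\mathcal K}(\cdot,f)f\quad\text{satisfies}\quad(\widetilde L\zeta,\zeta)\simeq\|\zeta\|_{H^1}^2\ \text{ on }H^1.\tag{2.2}$$
Note also that $(\Lambda Q,y^2Q)=-\|yQ\|^2$ and $(Q,\rho)=\frac12\|yQ\|^2$.

### 2.1 The profile equation

Let $\mathcal P$ be the space of real Schwartz functions $F(y,\varphi)$ on $\mathbb R\times\mathbb R/2\pi\mathbb Z$ that have only odd harmonics in $\varphi$. Put $\langle F,G\rangle=\frac1{2\pi}\iint FG\,dy\,d\varphi$. For $f\in\mathcal S(\mathbb R;\mathbb C)$ put $f^\sharp=fe^{i\varphi}+\bar fe^{-i\varphi}$, so that $\langle f^\sharp,g^\sharp\rangle=2(f,g)$.

We work with formal power series in $\varepsilon$. In this subsection a subscript $n$ denotes the coefficient of $\varepsilon^n$. Given $a,b\in\varepsilon\mathbb R[[\varepsilon]]$, define
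$$\mathcal D=\partial_\varphi+\varepsilon\partial_y,\qquad\Gamma=\Lambda+\varepsilon\partial_\varepsilon,\qquad\mathcal T=3\mathcal D-2\partial_\varphi+\varepsilon^2(-3\mathcal D+a\partial_y-b\Gamma).$$
The operators $\mathcal D$ and $\mathcal T$ will represent $\partial_x$ and $\partial_t$. They commute, because $\Gamma$ commutes with $\varepsilon\partial_y$. Since there is no zero harmonic, $\mathcal D$ is invertible on $\mathcal P[[\varepsilon]]$.

For $U\in\mathcal P[[\varepsilon]]$ set
$$\mathsf M=\langle U,U\rangle,\qquad\mathsf P=\langle\mathcal D^{-1}\partial_yU,U\rangle .$$
These represent the mass and the momentum of the envelope. The combination $\mathsf M-\varepsilon\mathsf P$ is Whitham's wave action [20].

**Proposition 2.1.** *There are $a,b\in\varepsilon\mathbb R[[\varepsilon]]$ and $U\in\mathcal P[[\varepsilon]]$ with*
$$a_1=0,\qquad b_1=\frac{\sqrt{17}}{5\pi},\qquad U_0=\kappa Q^\sharp,\qquad\mathsf M=M_*,\qquad\mathsf P=0,$$
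*such that*
$$\mathcal TU+\mathcal D(\mathcal D^2U+\varepsilon^2U^5)=0.\tag{2.3}$$

*Proof.* The left side of (2.3) equals $-\varepsilon^2\mathcal D\mathcal R$, where
$$\mathcal R=AU+3U-U^5-a\mathcal D^{-1}\partial_yU+b\mathcal D^{-1}\Gamma U,\qquad A=\varepsilon^{-2}(-\mathcal D^2-3+2\mathcal D^{-1}\partial_\varphi).$$
On the harmonic $e^{ik\varphi}$ we have $\varepsilon^2A=k^2-1+O(\varepsilon)$. On the first harmonic, with $\eta=-i\partial_y$,
$$A=3\eta^2-2\varepsilon\eta^3+2\varepsilon^2\eta^4+O(\varepsilon^3).\tag{2.4}$$

*Step 1: solution modulo the kernel.* For arbitrary $a,b$ we solve
$$\mathcal R=\alpha\,(iQ)^\sharp+\beta\,(Q')^\sharp,\qquad\alpha,\beta\in\varepsilon\mathbb R[[\varepsilon]].\tag{2.5}$$
We take $U_0=\kappa Q^\sharp$. The first harmonic of $\mathcal R_0$ then vanishes, because $10\kappa^4=3$.

Let $n\ge1$ and suppose that $U_0,\dots,U_{n-1}$ are known trigonometric polynomials in $\varphi$. The harmonics $|k|\ge3$ of (2.5) at order $n-2$ determine those of $U_n$. They vanish for $n=1$. The first harmonic at order $n$ is then an equation for the first harmonic $\psi_n$ of $U_n$:
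$$3L\psi_n+i\kappa a_nQ'-i\kappa b_n\Lambda Q=\alpha_n\,iQ+\beta_nQ'+(\text{known terms}).$$
It determines $\alpha_n$, $\beta_n$ and $\psi_n\perp\ker L$ uniquely.

Thus $U_n$ is a polynomial in $a_1,\dots,a_n,b_1,\dots,b_n$. By (2.1), it depends on $(a_n,b_n)$ only through the term
$$\kappa\Big(\frac{ia_n}6\,yQ-\frac{ib_n}{12}(y^2-c_0)Q\Big)^\sharp,\qquad c_0=\|yQ\|^2/m.\tag{2.6}$$
It follows that $\mathsf M_n$ does not depend on $(a_n,b_n)$, that $\mathsf P_n$ does not depend on $b_n$, and that
$$\partial\mathsf P_n/\partial a_n=4\kappa^2(-Q',yQ/6)=\kappa^2m/3\neq0.\tag{2.7}$$

*Step 2: conservation laws.* Let $\mathsf S=\langle AU,U\rangle+3\mathsf M-\frac13\langle U^5,U\rangle$. This is a power series, since the higher harmonics of $U$ are $O(\varepsilon^2)$.

We have $\langle\Gamma F,G\rangle+\langle F,\Gamma G\rangle=\varepsilon\partial_\varepsilon\langle F,G\rangle$. The symmetric operators $\varepsilon^2A$ and $\varepsilon\mathcal D^{-1}\partial_y$ commute with $\Gamma$. Therefore
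$$2\langle\mathcal R,\mathcal DU\rangle=-b\,\varepsilon\partial_\varepsilon\mathsf M,\qquad2\langle\mathcal R,\partial_yU\rangle=-b\,\partial_\varepsilon(\varepsilon\mathsf P),\tag{2.8}$$
$$2\langle\mathcal R,\Gamma U\rangle=(2+\varepsilon\partial_\varepsilon)\mathsf S-6\mathsf M-a\,\partial_\varepsilon(\varepsilon\mathsf P).\tag{2.9}$$
By (2.5), the identities (2.8) form a linear system for $(\alpha,\beta)$. Its matrix at $\varepsilon=0$ is diagonal and invertible. Consequently the property
$$\mathsf M-M_*=O(\varepsilon^{n+1}),\qquad\mathsf P=O(\varepsilon^{n+1})\tag{$H_n$}$$
implies $\mathcal R=O(\varepsilon^{n+2})$. By (2.9) it then implies
$$6\mathsf M_{n+1}=(n+3)\mathsf S_{n+1}.\tag{2.10}$$
Property $(H_0)$ always holds, so $\mathcal R=O(\varepsilon^2)$ for all $a,b$.

*Step 3: choice of $a$ and $b$.* Take $a_1=0$. We show in Appendix 5.1 that, when also $b_1=0$,
$$\mathsf M_1=\mathsf P_1=0,\qquad\mathsf S_2=-\frac{17}{2400}\kappa^2m.\tag{2.11}$$
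By Step 1, $(H_1)$ therefore holds for every $b_1$.

Since $\mathcal R=O(\varepsilon^2)$, we have $AU+3U-U^5=\varepsilon b_1\kappa(i\Lambda Q)^\sharp+O(\varepsilon^2)$. Moreover $\partial_{b_n}\mathsf S=2\langle AU+3U-U^5,\partial_{b_n}U\rangle$. So (2.6) gives
$$\partial\mathsf S_{n+1}/\partial b_n=\tfrac13\kappa^2b_1\|yQ\|^2,\qquad n\ge1.\tag{2.12}$$
As $\|yQ\|^2=\pi^2m/16$, integration in $b_1$ yields
$$\mathsf S_2=\kappa^2m\Big(\frac{\pi^2b_1^2}{96}-\frac{17}{2400}\Big).$$

Suppose that $a_1,\dots,a_n$ and $b_1,\dots,b_{n-1}$ have been chosen so that $(H_n)$ holds. This property does not involve the remaining coefficients. By (2.10), $\mathsf S_{n+1}$ depends on them only through $b_n$. We choose $b_n$ so that $\mathsf S_{n+1}=0$. For $n=1$ we take $b_1=\sqrt{17}/(5\pi)$. For $n\ge2$ the choice is possible by (2.12), since $b_1\ne0$. Then $\mathsf M_{n+1}=0$. By (2.7) we can choose $a_{n+1}$ so that $\mathsf P_{n+1}=0$, and $(H_{n+1})$ follows.

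By induction $\mathsf M=M_*$ and $\mathsf P=0$, and hence $\mathcal R=0$. ∎

### 2.2 Return to the physical variables

By Borel's lemma, every formal series with coefficients in a Fréchet space is the Taylor series of a smooth function of $\varepsilon$. We fix such a representative for each series that we use, and keep the same letter. Starting from a small positive value of $\varepsilon$, solve
$$\varepsilon'=-\varepsilon^3b(\varepsilon),\qquad X'=-3+3\varepsilon^2-\varepsilon a(\varepsilon),\qquad\gamma'=1-3\varepsilon^2 .$$
Since $(\varepsilon^{-3})'=3b_1+O(\varepsilon)$, these functions have the asymptotics stated in Theorem 1.2. In particular $\varepsilon^3\simeq t^{-1}$.

From now on $y=\varepsilon(t)(x-X(t))$ and $\varphi=x+\gamma(t)$. We write
$$[F](t,x)=\varepsilon^{1/2}F(\varepsilon,y,\varphi),\qquad\text{so that}\qquad\partial_x[F]=[\mathcal DF],\quad\partial_t[F]=[\mathcal TF].$$
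Call a function *negligible* if all its Schwartz seminorms in $x$ are $O(t^{-N})$ for every $N$. Identities between formal series become identities modulo negligible functions. Integration by parts in the nonzero harmonics gives
$$([F],[G])=\langle F,G\rangle+O(t^{-\infty}).\tag{2.13}$$
Thus $[U]$ solves (1.1) up to a negligible error, and its mass tends to $M_*$.

### 2.3 The radiation

For $x<0$ let $\xi=\sqrt{-x/(3t)}$ and $\Phi=-2t\xi^3$. Then $\Phi_x=\xi$, $\Phi_t=\xi^3$ and $\xi_t=3\xi^2\xi_x=-\xi/(2t)$. We seek a real formal solution of (1.1) of the form
$$\sum_{j\ge0}t^{-1/2-j}\sum_{k\text{ odd}}r_{j,k}(\xi)e^{ik\Phi},$$
with finite inner sums and smooth coefficients supported in $[2,3]$.

Apply $\partial_t+\partial_x^3$ to the term of index $(j,k)$. For $|k|\ge3$ the term is multiplied by $i(k-k^3)\xi^3$, up to terms smaller by a factor $t^{-1}$. For $k=\pm1$ it is multiplied by $-j/t$, up to terms smaller by a factor $t^{-2}$. At order $t^{-1/2-j}$ the nonlinearity involves only the $r_{l,k}$ with $l\le j-2$.

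Hence $r_{0,1}=\overline{r_{0,-1}}$ is free. The equation at order $t^{-1/2-j}$ determines $r_{j,k}$ for $|k|\ge3$ and, when $j\ge2$, also $r_{j-1,\pm1}$. We choose $r_{0,1}$ with $12\int|r_{0,1}|^2\xi\,d\xi=M-M_*$.

Borel's lemma in the variable $1/t$ gives a real function $r$, supported in $-27t\le x\le-12t$, which solves (1.1) up to a negligible error. Its mass tends to $M-M_*$. Since $\|\partial_x(r^5)\|_{H^k}\lesssim t^{-2}$, there is $u_+$ such that
$$\|r(t)-e^{-t\partial_x^3}u_+\|_{H^k}\lesssim_kt^{-1},\qquad\|u_+\|^2=M-M_*.\tag{2.14}$$

On the support of $r$ we have $|y|\gtrsim t^{2/3}$, so products of $r$ with $[U]$ are negligible. Therefore
$$v=[U]+r\quad\text{has a negligible residual}\quad R=\partial_tv+\partial_x(\partial_x^2v+v^5).$$
The potential $V=5v^4$ is bounded with all its derivatives, and
$$V=\varepsilon^2\sum_{j\in\{0,\pm2,\pm4\}}V_j(y)e^{ij\varphi}+O_{W^{1,\infty}}(\varepsilon^3),\qquad V_0=9Q^4,\quad V_{\pm2}=6Q^4,\quad V_{\pm4}=\tfrac32Q^4.\tag{2.15}$$

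## 3 The linearized flow

Let $\mathcal Lz=\partial_tz+\partial_x(\partial_x^2z+Vz)$. For a function on an interval $[T,T_1]$ we write
$$\|z\|_{(N)}=\sup_{T\le t\le T_1}t^N\|z(t)\|,$$
with the absolute value in place of $\|\cdot\|$ for scalar functions. In this section all constants are independent of $N$, $T$ and $T_1$.

**Proposition 3.1.** *There are $N_0$, $T_0$ and $C$ with the following property. If $N\ge N_0$, $T_0\le T<T_1$, and $z\in C^1([T,T_1];\mathcal S)$ is real with $z(T_1)=0$, then*
$$\|z\|_{(N)}\le C\|\mathcal Lz\|_{(N+6)} .$$

### 3.1 An estimate modulo six directions

**Lemma 3.2.** *Let $w\in C^1([T,T_1];\mathcal S)$ be real with $w(T_1)=0$. Put $h=\mathcal Lw$ and $\theta=\sum_{f\in\mathcal K}|(w,[f^\sharp])|$. If $N$ and $T$ exceed suitable fixed constants, then*
$$\|w\|_{(N)}\lesssim N^{-1/2}\big(\|h\|_{(N+1)}+\|\varepsilon^2\theta\|_{(N+1)}\big).$$

*Proof.* Let $D=-i\partial_x$, so that $(\partial_t-iD^3)w=-iD(Vw)+h$. We use two commutator estimates, with errors measured in the operator norm on $L^2$.

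First, let $q$ be the sum of an affine function and a function in $C_c^\infty$. Schur's test gives $\|[q(D),W]\|\lesssim\|\partial_xW\|_{L^\infty}$ for any multiplication operator $W$. By (2.15),
$$[q(D),V]=\varepsilon^2\sum_jV_je^{ij\varphi}\big(q(D+j)-q(D)\big)+O(\varepsilon^3).\tag{3.1}$$

Second, let $|n(\xi)|\lesssim(1+\xi^2)^{-1}$. Each derivative of $V_j(y)$ in $t$ or $x$ gains a factor $\varepsilon$, and $\partial_t\varphi=1+O(\varepsilon^2)$. Hence
$$\big[\partial_t-iD^3,\ \varepsilon^2V_je^{ij\varphi}n(D)\big]=-i\varepsilon^2V_je^{ij\varphi}(\Omega_jn)(D)+O(\varepsilon^3),\tag{3.2}$$
where $\Omega_j(\xi)=(\xi+j)^3-\xi^3-j$. Explicitly,
$$\Omega_{\pm2}=\pm6(\xi\pm1)^2,\qquad\Omega_{\pm4}=\pm12\big((\xi\pm2)^2+1\big).$$
So for $j\neq0$ the only resonance exchanges the frequencies $1$ and $-1$.

Fix a real even $\chi\in C_c^\infty(-\frac12,\frac12)$ equal to $1$ near $0$. Put $p(\xi)=1-\chi(\xi-1)-\chi(\xi+1)$ and $w^+=\chi(D-1)w$. Then $w=p(D)w+w^++\overline{w^+}$.

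*Step 1: nonresonant frequencies.* Let $q=\xi p^2$. We have
$$\frac d{dt}\|p(D)w\|^2=(-i[q(D),V]w,w)+2(h,p(D)^2w).$$
For $j\ne0$ the symbol $n_j=(q(\cdot+j)-q)/\Omega_j$ is smooth and $O((1+\xi^2)^{-1})$, because $q$ vanishes near $\pm1$. Let
$$\mathcal N=\varepsilon^2\sum_{j\ne0}V_je^{ij\varphi}n_j(D).$$
The operators $\mathcal N$, $D\mathcal N$, $\mathcal ND$ and $V$ are all $O(\varepsilon^2)$. By (3.1) and (3.2),
$$\Big|\frac d{dt}\Big(\|p(D)w\|^2-(\mathcal Nw,w)\Big)\Big|\lesssim t^{-1}\|w\|^2+\|h\|\,\|w\| .$$
Integration from $T_1$ gives
$$\|p(D)w\|_{(N)}\lesssim\big(\varepsilon(T)+N^{-1/2}\big)\|w\|_{(N)}+N^{-1/2}\|h\|_{(N+1)}.\tag{3.3}$$

*Step 2: the envelope equation.* Let $q_+(\xi)=\xi\chi(\xi-1)$. By (3.1),
$$(\partial_t-iD^3)w^+=-i\varepsilon^2\sum_jV_je^{ij\varphi}q_+(D+j)w+O_{L^2}(t^{-1}\|w\|+\|h\|).$$
For $j\in\{-2,\pm4\}$ the symbol $n_j^+=q_+(\cdot+j)/\Omega_j$ belongs to $C_c^\infty$. Define
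$$\tilde w=w^+-\varepsilon^2\sum_{j\in\{-2,\pm4\}}V_je^{ij\varphi}n_j^+(D)w .$$
Then $\|\tilde w-w^+\|_{H^1}\lesssim\varepsilon^2\|w\|$, and (3.2) shows that these three terms disappear from the equation for $\tilde w$. In the two remaining terms, $q_+(D)w=Dw^+$ and $e^{2i\varphi}q_+(D+2)w=D(e^{2i\varphi}\overline{w^+})$. Thus
$$(\partial_t+\partial_x^3)\tilde w=-\varepsilon^2\Big(V_0\partial_x\tilde w+V_2\partial_x\big(e^{2i\varphi}\overline{\tilde w}\big)\Big)+O_{L^2}(t^{-1}\|w\|+\|h\|).$$

Write $\tilde w=\varepsilon^{1/2}e^{i\varphi}\zeta(t,y)$. For $f\in\mathcal K$ we have $2(\zeta,f)=(w,[f^\sharp])+O(\varepsilon^2\|w\|)$. This controls the error made by replacing $L$ with $\widetilde L$, and we obtain
$$\partial_t\zeta=3i\varepsilon^2\widetilde L\zeta+\mathcal B\zeta+e,\qquad\|e\|\lesssim t^{-1}\|w\|+\|h\|+\varepsilon^2\theta,\tag{3.4}$$
where
$$\mathcal B\zeta=-\varepsilon^3\partial_y^3\zeta+\varepsilon(X'+3)\partial_y\zeta+\varepsilon^2b\Lambda\zeta-\varepsilon^3(V_0\partial_y\zeta+V_2\partial_y\bar\zeta).$$

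*Step 3: the propagator of (3.4).* Identify $\mathbb C$ with $\mathbb R^2$. The operator $\mathcal B$ is a linear combination, with real coefficients of size $O(t^{-1})$, of operators of the types
$$\partial_y^3,\qquad\partial_y,\qquad\Lambda,\qquad\mathcal V\partial_y,\qquad\mathcal V,\tag{3.5}$$
where $\mathcal V(y)$ denotes a fixed symmetric matrix with Schwartz entries.

For any such combination, the homogeneous equation is well posed in both time directions in the Sobolev spaces and in $\mathcal S$. This is the standard energy method, since the generator is skew-symmetric up to a bounded operator. Moreover
$$\Big|\frac d{dt}(\widetilde L\zeta,\zeta)\Big|=2|(\widetilde L\zeta,\mathcal B\zeta)|\lesssim t^{-1}\|\zeta\|_{H^1}^2 .$$
Indeed, the first three operators in (3.5) are skew-symmetric, and their commutators with $\widetilde L$ map $H^1$ to $H^{-1}$. For the fourth we use $(-\zeta'',\mathcal V\zeta')=\frac12(\mathcal V'\zeta',\zeta')$. By (2.2), the propagator $\mathcal U(t,\tau)$ has norm $O((\tau/t)^{C_0})$ on $H^1$ for $t\le\tau$, with a fixed exponent $C_0$.

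Conjugate the adjoint equation by multiplication by $i$. It becomes $\partial_t\zeta=3i\varepsilon^2\widetilde L\zeta-i\mathcal B^*i^{-1}\zeta$, which is of the same form. So $\mathcal U(t,\tau)^*$ obeys the same bound on $H^1$, after increasing $C_0$. By duality $\mathcal U(t,\tau)$ obeys it on $H^{-1}$, and by interpolation on $L^2$.

For $N\ge2C_0$, Duhamel's formula now gives $\|\zeta\|_{(N)}\lesssim N^{-1}\|e\|_{(N+1)}$. Hence
$$\|w^+\|_{(N)}\lesssim\big(\varepsilon(T)^2+N^{-1}\big)\|w\|_{(N)}+N^{-1}\big(\|h\|_{(N+1)}+\|\varepsilon^2\theta\|_{(N+1)}\big).$$
We add (3.3) and absorb the terms in $\|w\|_{(N)}$. ∎

### 3.2 The symmetry directions

On formal series define
$$\mathbf L=\mathcal T+\mathcal D(\mathcal D^2+5\varepsilon^2U^4),\qquad\mathbf L^\dagger=\mathcal D^{-1}\mathbf L\mathcal D,\qquad\omega(F,G)=\langle\mathcal D^{-1}F,G\rangle .$$
For a scalar series $s$ put $\dot s=-\varepsilon^3b\,\partial_\varepsilon s$. The form $\omega$ is antisymmetric, and
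$$\mathbf L(sF)=s\mathbf LF+\dot sF,\qquad\omega(F,G)^{\displaystyle\cdot}=\omega(\mathbf LF,G)+\omega(F,\mathbf LG).\tag{3.6}$$
Introduce the four series
$$F_1=\mathcal DU,\qquad F_2=\Gamma U-\frac ab\,\partial_yU,\qquad F_3=\partial_yU,\qquad F_4=y\mathcal DU+\frac\varepsilon2U,$$
and set $Z_j=\mathcal D^{-1}F_j$. Since $a/b=O(\varepsilon)$, their values at $\varepsilon=0$ are
$$(F_j)=\kappa\,(iQ,\ \Lambda Q,\ Q',\ iyQ)^\sharp,\qquad(Z_j)=\kappa\,(Q,\ -i\Lambda Q,\ -iQ',\ yQ)^\sharp.\tag{3.7}$$

**Lemma 3.3.** *There are $c_{jl}\in\mathbb R[[\varepsilon]]$, with $c_{11}=0$ and $c_{jj}=O(\varepsilon^3)$, such that*
$$\mathbf LF_j=\sum_{l\le j}c_{jl}F_l,\qquad\mathbf L^\dagger Z_j=\sum_{l\le j}c_{jl}Z_l .$$
*Moreover $\langle F_l,Z_j\rangle=0$ for $l=1,2$ and all $j$.*

*Proof.* Applying $\mathcal D$, $\partial_\varphi$ and $\mathcal T$ to (2.3) shows that $\mathbf L$ annihilates $\mathcal DU$, $\partial_\varphi U$ and $\mathcal TU$. It therefore annihilates $F_1$, $\varepsilon F_3$ and
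$$G=(3\mathcal D-2\partial_\varphi-\mathcal T)U=\varepsilon^2(3F_1+bF_2).$$
By (3.6),
$$\mathbf LF_2=6\varepsilon^2F_1+\varepsilon\partial_\varepsilon(\varepsilon^2b)F_2,\qquad\mathbf LF_3=\varepsilon^2bF_3 .$$
Next, $[\mathcal D,y/\varepsilon]=1$ and $[\mathcal T,y/\varepsilon]=3-3\varepsilon^2+\varepsilon a$. Together with (2.3) this gives
$$\mathbf L(\varepsilon^{-1}F_4)=(3-3\varepsilon^2+\varepsilon a)F_1-3\mathcal TU .$$
Since $\mathcal TU=F_1+2\varepsilon F_3-G$, the right side is a combination of $F_1,F_2,F_3$. This gives the formula for $\mathbf LF_4$, with $c_{44}=-\varepsilon^2b$. Applying $\mathcal D^{-1}$ gives the formulas for the $Z_j$.

For the last assertion, $\omega(F_1,F_j)=\langle U,F_j\rangle$ vanishes for all $j$, by integration by parts and because $\mathsf M$ is constant. Also $\omega(F_2,F_3)=-\frac12\partial_\varepsilon(\varepsilon\mathsf P)=0$. Thus $\omega$ vanishes on the span of $F_1,F_2,F_3$. By (3.6), the series
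$$s=\omega(G,\varepsilon^{-1}F_4)=\varepsilon b\,\omega(F_2,F_4)$$
satisfies $\dot s=0$. It has no constant term, so it is zero. ∎

### 3.3 Proof of Proposition 3.1

Let $g=\mathcal Lz$ and $\delta=\|g\|_{(N+5)}+\|z\|_{(N-2)}$. Both $\|g\|$ and any term of size $O(t^{-\infty})\|z\|$ are $O(\delta t^{-N-5})$. For each fixed series $Z$,
$$\frac d{dt}(z,[Z])=(\mathcal Lz,[Z])+(z,[\mathbf L^\dagger Z])+O(t^{-\infty})\|z\|.\tag{3.8}$$
We shall also use the following consequence of Gronwall's lemma:
$$|\sigma'|\le Ct^{-1}|\sigma|+\delta t^{-k-1},\quad\sigma(T_1)=0,\quad k\ge C+1\quad\Longrightarrow\quad|\sigma|\le\delta t^{-k}.\tag{3.9}$$
Apply (3.8), Lemma 3.3 and (3.9) successively for $j=1,\dots,4$. This yields
$$|(z,[Z_j])|\lesssim\delta t^{j-N-5}\le\delta t^{-N-1}.\tag{3.10}$$

We now choose two more test functions. Let $f$ be a Schwartz function. Up to $O(\varepsilon^3)$, the series $\mathbf L^\dagger f^\sharp$ is the sum of $-3\varepsilon^2(L(if))^\sharp$ and terms of order $\varepsilon^2$ in the harmonics $k=\pm3,\pm5$. On these harmonics $\mathbf L^\dagger=i(k-k^3)+O(\varepsilon)$. So there is $G_f=f^\sharp+O(\varepsilon^2)$ with
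$$\mathbf L^\dagger G_f=-3\varepsilon^2(L(if))^\sharp+O(\varepsilon^3).\tag{3.11}$$
We use $f=i\rho$ and $f=y^2Q$. For these, $L(if)$ equals $-y^2Q$ and $-4i\Lambda Q$, which are multiples of elements of $\mathcal K$.

Decompose
$$z=\sigma_1[F_1]+\sigma_2[F_2]+w,\qquad(w,[G_{i\rho}])=(w,[G_{y^2Q}])=0.\tag{3.12}$$
By (3.7), the matrix of this system for $(\sigma_1,\sigma_2)$ converges to an invertible diagonal matrix. Hence the decomposition is unique for large $t$, it is $C^1$ in time, and $|\sigma_1|+|\sigma_2|+\|w\|\lesssim\|z\|$. In particular all three vanish at $T_1$.

By Lemma 3.3 and (2.13), estimate (3.10) also holds with $w$ in place of $z$. With (3.7) and (3.12), this controls all six directions in $\mathcal K$:
$$\theta\lesssim\varepsilon\|w\|+\delta t^{-N-1}.$$

Put $d_1=\sigma_1'+6\varepsilon^2\sigma_2$ and $d_2=\sigma_2'+c_{22}\sigma_2$. Then
$$\mathcal Lw=-d_1[F_1]-d_2[F_2]+O_{L^2}(\delta t^{-N-5}).$$
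Differentiate the orthogonality conditions in (3.12), using (3.8) for $w$ and (3.11). The same invertible matrix appears, and we get
$$|d_1|+|d_2|\lesssim\varepsilon^2\theta+\varepsilon^3\|w\|+\delta t^{-N-5}\lesssim t^{-1}\|w\|+\delta t^{-N-1}.$$

Lemma 3.2 now gives $\|w\|_{(N)}\lesssim N^{-1/2}(\|w\|_{(N)}+\delta)$. For large $N$ we conclude that $\|w\|_{(N)}\lesssim\delta$, and then $|d_j|\lesssim\delta t^{-N-1}$. By (3.9), $|\sigma_2|\lesssim\delta t^{-N}$ and $|\sigma_1|\lesssim\delta t^{1-N}$. Thus
$$\|z\|_{(N-1)}\lesssim\delta\le\|g\|_{(N+5)}+T^{-1}\|z\|_{(N-1)}.$$
For large $T_0$ the last term is absorbed. Replacing $N$ by $N+1$ finishes the proof. ∎

## 4 Construction of the solution

### 4.1 Proof of Theorem 1.2

By Kato [4], Schwartz data give a unique Schwartz solution of (1.1), which continues as long as its $H^2$ norm stays bounded. For large integers $n$, let $u_n$ be the solution with $u_n(n)=v(n)$. The difference $z=u_n-v$ satisfies
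$$\mathcal Lz=-R-\partial_xG,\qquad G=(v+z)^5-v^5-5v^4z,\qquad z(n)=0.\tag{4.1}$$
All constants below are independent of $n$ and $T$.

Let $N\ge N_1=\max(N_0,11)$. Suppose that $\|z\|_{H^2}\lesssim t^{-N}$ on $[T,n]$, with $T\ge T_0$. Then $\|\mathcal Lz\|\lesssim_Nt^{-2N}$. Proposition 3.1 gives $\|z\|\lesssim_Nt^{6-2N}$, and Lemma 5.1(i) below gives
$$\|z\|_{H^2}\lesssim_Nt^{10-2N}\quad\text{on }[T,n].\tag{4.2}$$

Take first $N=N_1$ and enlarge $T_0$. Then (4.2) improves the bound $\|z\|_{H^2}\le t^{-N_1}$ to $\|z\|_{H^2}\le\frac12t^{-N_1}$. By continuity, $u_n$ exists on $[T_0,n]$ and satisfies this bound there.

Iterating (4.2), we find $\|z\|_{H^2}\lesssim_Nt^{-N}$ on $[T_0,n]$ for every $N$. By Lemma 5.1, the same holds for every Schwartz seminorm of $z$.

Bounded subsets of $\mathcal S$ are relatively compact, and the equation bounds $\partial_tu_n$. By Ascoli's theorem, a subsequence of $(u_n)$ converges in $\mathcal S$, locally uniformly on $[T_0,\infty)$. The limit $u$ solves (1.1), and $u-v$ is negligible. Its mass is $\lim_{t\to\infty}\|v(t)\|^2=M$.

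Finally $B=[U_0]$, so $\|[U]-B\|_{H^k}\lesssim_k\varepsilon$. Together with (2.14), this proves the stated asymptotics. A translation in time moves $T_0$ to $0$. ∎

### 4.2 Proof of Corollary 1.3

We have $\|B(t)\|^2\to M_*$ and
$$|\hat B(t,\xi)|\lesssim\varepsilon^{-1/2}\sum_\pm|\hat Q((\xi\pm1)/\varepsilon)|,\qquad\text{so}\qquad\int|\xi|^{-1/2}|\hat B(t,\xi)|\,d\xi\lesssim\varepsilon^{1/2}.$$
If $\hat W$ is bounded and compactly supported, then $\lambda^{1/2}|\hat W(\lambda\xi)|\le C_W|\xi|^{-1/2}$ for all $\lambda>0$. By density, for every $W\in L^2$,
$$\sup_{\lambda>0}\int\lambda^{1/2}|\hat W(\lambda\xi)|\,|\hat B(t,\xi)|\,d\xi\longrightarrow0\qquad\text{as }t\to+\infty .$$
Hence $B(t_n)$ is asymptotically orthogonal to $e^{-t_n\partial_x^3}(u_+-f)$ and to each rescaled profile in (1.2). By Theorem 1.2, the scalar product of $B(t_n)$ with the function inside the norm in (1.2) tends to $M_*$. The Cauchy–Schwarz inequality concludes the proof. ∎

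## 5 Appendices

### 5.1 The second order coefficient

We prove (2.11). From $Q''=Q-Q^5$ and $Q'^2=Q^2-\frac13Q^6$ one obtains
$$\|Q'\|^2=\frac m2,\quad\int Q^6=\frac{3m}2,\quad\int Q^{10}=\frac{27m}8,\quad\|Q''\|^2=\frac{11m}8,\quad(Q''',yQ)=\frac{3m}4 .$$
The value $\|yQ\|^2=\pi^2m/16$ used above follows from $\int\operatorname{sech}s\,ds=\pi$ and $\int s^2\operatorname{sech}s\,ds=\pi^3/4$.

Let $a_1=b_1=0$. By (2.4), $U_1=\kappa(ig)^\sharp$ with $3L_-g=2Q'''$. Since $Q'''=Q'-5Q^4Q'$, (2.1) gives
$$g=-\tfrac13yQ-\tfrac56Q'.$$
Therefore
$$(Q',g)=\frac m6-\frac{5m}{12}=-\frac m4,\qquad(Q''',g)=-\frac m4+\frac{55m}{48}=\frac{43m}{48}.$$

Clearly $\mathsf M_1=2\langle U_0,U_1\rangle=0$. On the first harmonic, $\mathcal D^{-1}\partial_y=\eta-\varepsilon\eta^2+O(\varepsilon^2)$. Hence
$$\mathsf P_1=2\kappa^2\big(-2(Q',g)-\|Q'\|^2\big)=0 .$$

The first harmonic of $U_2$ does not contribute to $\mathsf S_2$, because $U_0$ solves the first harmonic equation at order zero. The terms involving only $U_0$ and $U_1$ contribute
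$$2\kappa^2\Big(2\|Q''\|^2+3(L_-g,g)-4(Q''',g)\Big)=2\kappa^2m\Big(\frac{11}4-\frac{43}{24}\Big).$$

Let $H$ be the sum of the higher harmonics of $U_2$. The third and fifth harmonics of $U_0^5$ are $5\kappa^5Q^5$ and $\kappa^5Q^5$. So those of $H$ are $\frac58\kappa^5Q^5$ and $\frac1{24}\kappa^5Q^5$. The contribution of $H$ is
$$\langle(-\partial_\varphi^2-1)H,H\rangle-2\langle U_0^5,H\rangle=-2\Big(\frac{25}8+\frac1{24}\Big)\kappa^{10}\int Q^{10}=-2\kappa^2m\cdot\frac{19}6\cdot\frac9{100}\cdot\frac{27}8 .$$
Adding the two contributions,
$$\mathsf S_2=2\kappa^2m\,\frac{13200-8600-4617}{4800}=-\frac{17}{2400}\kappa^2m .\qquad∎$$

### 5.2 Regularity and decay of the remainder

**Lemma 5.1.** *Let $z$ be a Schwartz solution of (4.1) on $[T,n]$ with $\|z\|_{H^2}\lesssim t^{-2}$. The following hold with constants independent of $T$ and $n$.*

*(i) If $\|z\|\lesssim t^{-N}$, $k\ge1$ and $N>2k$, then $\|z\|_{H^k}\lesssim_{k,N}t^{2k-N}$.*

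*(ii) If $\|z\|\lesssim_Nt^{-N}$ for every $N$, then every Schwartz seminorm of $z$ is $O(t^{-N})$ for every $N$.*

*Proof.* (i) Let
$$E_k=\int(\partial_x^kz)^2-\frac{2k+1}3V(\partial_x^{k-1}z)^2\,dx .$$
The time derivative of the first term contains $-(2k+1)\int V_x(\partial_x^kz)^2$. The Airy part of the derivative of the second term cancels it.

The function $G$ is a polynomial in $z$, vanishing to second order, whose coefficients are bounded with all their derivatives. One integration by parts and the Moser product estimates [16] give
$$|(\partial_x^{k+1}G,\partial_x^kz)|\lesssim\|z\|_{W^{1,\infty}}\|z\|_{H^k}^2 .$$
Hence
$$|E_k'|\lesssim\big(\|z\|_{H^{k-1}}+t^{-2}\|z\|_{H^k}+\|R\|_{H^k}\big)\|z\|_{H^k}.$$
By interpolation, $\|z\|_{H^{k-1}}\lesssim t^{-2}\|z\|_{H^k}+t^{2k-2}\|z\|$ and $\|z\|_{H^k}^2\lesssim|E_k|+\|z\|^2$. Therefore
$$|E_k'|\lesssim t^{-2}|E_k|+t^{4k-2-2N}.$$
Since $E_k(n)=0$, Gronwall's lemma gives (i).

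(ii) By (i), all Sobolev norms of $z$ are $O(t^{-\infty})$. Write $(v+z)^5-v^5=Wz$, so that $|W|+|W_x|\lesssim|v|+t^{-2}$. Let $\langle x\rangle=(1+x^2)^{1/2}$, $\phi=\langle x\rangle^{2k}$ and $J=\|\langle x\rangle^kz\|$. Then
$$(J^2)'=\int-3\phi'z_x^2+(\phi'''+\phi'W-\phi W_x)z^2-2\phi Rz\;dx .$$
We have $\langle x\rangle^k|v|\lesssim t^k$. Integration by parts gives $\int|\phi'|(z^2+z_x^2)\lesssim J\|\langle x\rangle^{k-1}z\|_{H^2}$. The interpolation inequality of Nahas–Ponce [12] gives
$$\|\langle x\rangle^{k-1}z\|_{H^2}\lesssim J^{1-1/k}\|z\|_{H^{2k}}^{1/k}.$$
By Young's inequality, $|(J^2)'|\lesssim t^{-2}J^2+O(t^{-\infty})$. Since $J(n)=0$, we get $J=O(t^{-\infty})$ for every $k$. These norms and the Sobolev norms generate the topology of $\mathcal S$. ∎
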